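\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\He}{\mathrm{He}}

\title[Closed self-shrinkers]{Closed self-shrinkers with almost constant norm of the second fundamental form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete self-shrinker with constant squared norm $S$ of the second fundamental form is conjectured to have $S=0$ or $S=1$. We show that this conjecture is asymptotically false. For every $k$ and in every sufficiently large dimension, we construct a closed embedded self-shrinker on which $S$ is uniformly as close to $2^k-1$ as we wish, while $f_3$ and $f_4$ are almost constant too. We also obtain closed embedded minimal hypersurfaces of spheres on which $S/n$ is almost constant and arbitrarily large.
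\end{abstract}

\maketitle

\section{Introduction}

By Huisken's monotonicity formula \cite{H}, the blow-ups at a singular point of a mean curvature flow shrink homothetically. Their smooth time slices are the \emph{self-shrinkers}, the hypersurfaces $X:M^n\to\R^{n+1}$ with
$$\vec H+X^\perp=0 .$$
We write $\lambda_i$ for the principal curvatures, $S=\sum_i\lambda_i^2$ and $f_j=\sum_i\lambda_i^j$. The hyperplane has $S=0$, and $S^m(\sqrt m)\times\R^{n-m}$ has $S=1$. The counterpart of Chern's conjecture for self-shrinkers asserts that no other complete self-shrinker has constant $S$.

For $n=2$ this is due to Ding and Xin \cite{DX} and to Cheng and Ogata \cite{CO}. For $n=3$, Cheng, Z. Li and Wei \cite{CLW1} proved it when $f_4$ is also constant, and Fu and Yang \cite{FY} and Guan and Zhao \cite{GZ} removed that assumption. In higher dimensions, the main evidence consists of results in which $n$ plays no role. Under polynomial volume growth, Cheng and Wei \cite{CW} excluded constant values in $(1,10/7)$. In the same class, Ding and Xin \cite{DX} showed without assuming constancy that $1\le S\le1+\delta$ forces $S\equiv1$, and Lei, Xu and Xu \cite{LXX2} obtained $\delta=1/18$. Recently Cheng, F. Li and Wei \cite{CLW2}, extending a theorem of Cheng and Li, proved the following.

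\vskip2mm
\noindent{\bf Theorem CLW.} {\it If a complete self-shrinker in $\R^{n+1}$ has sub-exponential volume growth and constant $S$ and $f_3$, then $S=0$ or $S=1$.}
\vskip2mm

One may therefore expect a rigidity that is uniform in the dimension: if $S$ is almost constant, then it should be close to $0$ or $1$, or at least bounded by a universal constant. We show that this fails, even for closed embedded hypersurfaces on which $f_3$ and $f_4$ are almost constant as well.

\begin{theorem}\label{main}
Let $k\ge1$ be an integer and let $\varepsilon>0$. For every sufficiently large $n$, there is a closed embedded self-shrinker $M^n\subset\R^{n+1}$ such that, at every point,
$$|S-(2^k-1)|<\varepsilon\qquad\text{and}\qquad\max_i|\lambda_i|<\varepsilon .$$
In particular, $|f_j|\le\varepsilon^{j-2}S$ for all $j\ge3$.
\end{theorem}

The construction carries over to Chern's original setting. By M\"unzner's theorem \cite{Mu}, isoparametric minimal hypersurfaces of the unit sphere $S^{n+1}$ satisfy $S\le5n$. The stronger version of Chern's conjecture (see \cite{LXX1,LXXZ}) predicts that a closed minimal hypersurface with $S\ge5n$ is isoparametric. This is false with any constant in place of $5$, and no pinching of $\max S/\min S$ repairs it.

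\begin{theorem}\label{sphere}
Let $k\ge2$ be an integer and let $\varepsilon>0$. For infinitely many $n$, there is a closed embedded minimal hypersurface of $S^{n+1}$ with $|S/n-(2^k-1)|<\varepsilon$ at every point.
\end{theorem}

\begin{remark}
The conjectures for exactly constant $S$ are not settled here, since our dimensions grow as $\varepsilon\to0$. Theorem \ref{main} shows that a proof cannot be stable uniformly in $n$, and that Theorem CLW is not. The case $k=2$ also shows that the theorem of Ding and Xin cannot hold in all dimensions with any $\delta>2$.
\end{remark}

We start from a round sphere and repeatedly apply an operation that doubles $S+1$. The operation perturbs a self-shrinker and pulls it back by a Clifford map. Such maps come from Ferus, Karcher and M\"unzner \cite{FKM}, and Radeschi \cite{R} composed them with foliations. Reduction to a weighted quotient goes back to Hsiang and Lawson \cite{HL}; for closed examples generated by curves, see \cite{A,Mc,LW}. Our measure of the distance from an eigenfunction to a Gamma variable is borrowed from Stein's method \cite{NP}.

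The difficulty lies in repeating the operation. Each step creates eigenvalues of the Jacobi operator that are very close to resonant values, and we must show that the resonances are not exact. We express the discrepancies through second variations of the area. These obey a linear recursion with integer coefficients, and a parity argument shows that they never vanish.

\section{Preliminaries}

Let $\D=\Delta_g+W$, where $W$ is a vector field. Put $\Gamma(u,v)=g(\nabla u,\nabla v)$ and $\Gamma(u)=\Gamma(u,u)$. The manifold is \emph{weighted} if $\D$ is symmetric with respect to a given smooth measure $\mu$. For a closed embedded hypersurface $\Sigma=\{F=0\}$, the weighted mean curvature and the weighted area are
\begin{equation}\label{HA}
\HH=\Gamma(F)^{-\frac12}\Bigl(\D F-\frac{\Gamma(F,\Gamma(F))}{2\Gamma(F)}\Bigr),\qquad
|\Sigma|=\int\delta(F)\,\Gamma(F)^{\frac12}d\mu .
\end{equation}
Integrals over $\Sigma$ refer to this area, and $\Sigma$ is \emph{minimal} if $\HH=0$.

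Let $\nu$ be the unit normal and $d$ the signed distance. At a minimal $\Sigma$, a variation $u\nu$ changes $\HH$ by $-Lu$, where
$$L=\Delta_\Sigma+W^\top+V,\qquad V=-\Gamma(d,\D d).$$
For $\LL=\Delta-\langle X,\nabla\,\cdot\,\rangle$ on Euclidean space, the minimal hypersurfaces are the self-shrinkers. There $V=S+1$, $LH=2H$, and $L\nu_i=\nu_i$ for the components of $\nu$ (see \cite{CM}). For the Laplacian of $S^{n+1}$ we have $V=S+n$ and $L\nu_i=n\nu_i$.

Each manifold will carry a compact group of symmetries, and functions and hypersurfaces are understood to be invariant. If $L$ is invertible, the implicit function theorem gives, for every invariant operator near $\D$, a unique minimal hypersurface near $\Sigma$. It depends smoothly on the operator, and so do its simple eigenvalues.

A proper surjective smooth map $\pi$ is a \emph{reduction with factor} $c>0$ if $\widehat\D(u\circ\pi)=c(\D u)\circ\pi$ for all smooth $u$.

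\begin{lemma}\label{red}
The preimage of a closed embedded minimal hypersurface under such a map is closed, embedded and minimal. Moreover $\widehat V=cV\circ\pi$ and $\widehat L(u\circ\pi)=c(Lu)\circ\pi$.
\end{lemma}

\begin{proof}
We have $\widehat\Gamma(u\circ\pi)=c\,\Gamma(u)\circ\pi$. So $\pi$ is a submersion and $\widehat d=c^{-1/2}d\circ\pi$. This gives the formula for $\widehat V$, and it gives $\widehat\HH=\sqrt c\,\HH\circ\pi$ for every hypersurface. Linearizing the latter gives the formula for $\widehat L$.
\end{proof}

On $\R$ and on $\R^q$, with $E$ the Euler field, put
$$\D^\tau=(1+\tau x)\partial_x^2-x\partial_x,\qquad \mathcal S_\delta=\LL-\delta(E^2-E).$$
The first operator is symmetric for the Gamma density $\gamma_\tau$ with mean $0$, variance $1$ and third moment $2\tau$. The second is symmetric for the density $(1-\delta|w|^2)^{(1/\delta-q-1)/2}$. On compact sets, both are smooth deformations of the Gaussian structure.

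\begin{lemma}\label{maps}
{\rm(1)} The function $x=(|X|^2-p)/\sqrt{2p}$ reduces $\LL$ on $\R^p\setminus\{0\}$ to $\D^\tau$, $\tau=\sqrt{2/p}$, with factor $2$.

{\rm(2)} Let $K$ be a multiple of $2^q$ and let $t=\sqrt{2/K}$. Over $\{t|w|<1\}$, the Laplacian of $S^{K-1}$ reduces to $\mathcal S_{t^2}$ with factor $2K$. Likewise, $\LL$ on $\R^K$ reduces with factor $2$ to the operator
$$\D^t_s+(1+ts)^{-1}\mathcal S_{t^2},\qquad(s,w)\in\R\times\R^q .$$
\end{lemma}

\begin{proof}
(1) follows from $\LL x=-2x$ and $\Gamma(x)=2(1+\tau x)$.

For (2), tensor products of the real Pauli matrices give symmetric matrices $P_1,\dots,P_q$ on $\R^K$ with zero diagonal and $P_aP_b+P_bP_a=2\delta_{ab}I$. Put
\begin{equation}\label{cliff}
s=\frac{|Z|^2-K}{\sqrt{2K}},\qquad w_a=\frac{\langle P_aZ,Z\rangle}{t\,|Z|^2}.
\end{equation}
On the unit sphere, $\Delta w_a=-2Kw_a$ and $\Gamma(w_a,w_b)=2K(\delta_{ab}-t^2w_aw_b)$. Over the ball, $w$ is thus a proper submersion that attains $0$, so it is onto. The last assertion follows in polar coordinates.
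\end{proof}

\noindent{\bf Responses.} Let a weighted structure depend on a parameter $\eta$, and let $\Sigma_0$ be minimal at $\eta=0$. Extend $\Sigma_0$ to any family $\Sigma_\eta$, and put $e=\partial_\eta\HH|_{\eta=0}$. Write $[\,\cdot\,]_2$ for the coefficient of $\eta^2$. If $e\perp\ker L$, the \emph{response} of $\Sigma_0$ is
\begin{equation}\label{resp}
\bigl[\,|\Sigma_\eta|\,\bigr]_2+\tfrac12\langle e,L^{-1}e\rangle .
\end{equation}
Adding $\phi$ to the normal speed adds $\langle e,\phi\rangle-\frac12\langle\phi,L\phi\rangle$ to the first term and replaces $e$ by $e-L\phi$. So the response does not depend on the family.

All computations involving $\eta$ are made modulo $\eta^3$. The probability densities below are then Gaussian densities times polynomials, and $\E$ denotes the mean.

We use two deformations of a Gaussian line $\R_z$. The first is $\D^\eta$. For the second, take a circle on which $\xi=\sqrt2\cos(\sqrt\omega\,\theta)$ is defined, and put on $\R\times S^1$
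$$\mathcal E_\omega^\eta=(1+\omega\eta^2-\omega\eta\xi)\Bigl(\bigl(1+\omega\eta^2(1-z^2)\bigr)\partial_z^2-z\partial_z\Bigr)+\partial_\theta^2 .$$
This operator is symmetric for the density $\gamma_0(z)(1-\frac14\omega\eta^2\He_4(z))$, where $\He_j$ are the monic Hermite polynomials. Modulo $\eta^3$, it has eigenfunctions $z\varphi_1(\theta)$ and $(z^2-1)\varphi_2(\theta)$ with eigenvalues $-1$ and $-2$. Indeed, the condition is $\varphi_j''+j\omega\eta(\xi-j\eta)\varphi_j=0$, and it is solvable with $\varphi_j=1+j\eta\xi+O(\eta^2)$. We normalize by $\E\varphi_1^2=1$ and $\E\varphi_2=1$.

\vskip2mm
\noindent{\bf Pairs.} A \emph{pair} $(Y,\Sigma)$ consists of a weighted manifold $Y$ and a closed embedded hypersurface $\Sigma\subset Y\times\R_x$ that is minimal for $\D_Y+\D^0$ and symmetric under $x\mapsto-x$. As for self-shrinkers, $L\nu_x=\nu_x$. For $r\ge1$, put
$$D_r=2^{-r}\mathbb Z\cap[0,\infty),\qquad\Omega_r=\bigl(D_r\cap(0,2)\bigr)\setminus\{1\}.$$
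The pair is \emph{$r$-regular} if the eigenvalue $1$ is simple and $L$ has no other eigenvalue in $D_r$.

In that case $\Sigma$ deforms to a minimal hypersurface $\Sigma_\tau$ for $\D_Y+\D^\tau$, whose area is even in $\tau$. With $\sigma=d_{xx}|_\Sigma$, define
\begin{equation}\label{inv}
\begin{aligned}
m&=\int_\Sigma\nu_x^2,\qquad\qquad|\Sigma_\tau|=|\Sigma|+a\tau^2+O(\tau^4),\\
v(\omega)&=(2-\omega)\int_\Sigma\bigl(\tfrac14\He_4(x)+\tfrac12\He_2(x)\nu_x^2\bigr)\\
&\qquad+(2-\omega)^2\Bigl(\tfrac12\langle\sigma,(L-\omega)^{-1}\sigma\rangle-\tfrac18\int_\Sigma\nu_x^4\Bigr).
\end{aligned}
\end{equation}
Here $\omega\in\Omega_r\cup\{1\}$. The value $1$ is allowed because $\sigma\perp\nu_x$ by symmetry. By definition, $a$ is the response of $\Sigma$ to $\D^\eta$.

\begin{lemma}\label{ident}
The response of $\Sigma\times S^1$ to $\mathcal E^\eta_\omega$ is $v(\omega)$.
\end{lemma}

\begin{proof}
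We first derive formulas that will be used again. Let $x$ be a proper function on a weighted probability space $Z$, all depending on $\eta$. Suppose that
$$\D_Zx=-x,\qquad\Gamma(x)=1+\tau x+G,\qquad G=\eta G_1+O(\eta^2),$$
where $\tau$ is small and even in $\eta$, and that
$$\E e^{i\lambda x}=\widehat\gamma_\tau(\lambda)\bigl(1+\eta^2\Phi(\lambda)\bigr).$$
Then $x$ has a density $\gamma_\tau(1+\eta^2\chi)$, and $\E[G\,|\,x]=\eta^2\bar G$, where
\begin{equation}\label{four}
\widehat{\gamma_\tau\chi}=\Phi\,\widehat\gamma_\tau,\qquad
\widehat{\gamma_\tau\bar G}=-(1-i\tau\lambda)\lambda^{-1}\Phi'\,\widehat\gamma_\tau .
\end{equation}
The second formula comes from $\E[xe^{i\lambda x}]=i\lambda\E[\Gamma(x)e^{i\lambda x}]$.

Let $\widehat\Sigma\subset Y\times Z$ be the preimage of $\Sigma_\tau$, and let $d$ be the signed distance to $\Sigma_\tau$. On $\widehat\Sigma$ we have $\D d=Gd_{xx}$, and nearby $\Gamma(d)=1+Gd_x^2$. So \eqref{HA} gives
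\begin{equation}\label{pull}
\begin{aligned}
|\widehat\Sigma|&=|\Sigma_\tau|+\eta^2\int_{\Sigma_\tau}\Bigl(\chi+\tfrac12\bar Gd_x^2-\tfrac18\E[G_1^2\,|\,x]\,d_x^4\Bigr),\\
e&=G_1d_{xx}-\tfrac12\Gamma(d,G_1d_x^2).
\end{aligned}
\end{equation}
If $\tau=0$, then $d_x=\nu_x$ and $\Gamma(d,d_x)=0$. If moreover $\Phi=\frac14\beta\lambda^4$, then $\chi=\frac14\beta\He_4$ and $\bar G=\beta\He_2$.

For $\mathcal E^\eta_\omega$, take $x=z\varphi_1$ and $\tau=0$. Then $G_1=(2-\omega)\xi$, so $e=(2-\omega)\xi\sigma$. Since $\varphi_1^2$ has variance $4\eta^2$, we get $\Phi=\frac14(2-\omega)\lambda^4$. Inserting this into \eqref{pull} and \eqref{resp} gives $v(\omega)$.
\end{proof}

\noindent{\bf Rotating a pair.} Let $(Y,\Sigma)$ be $r$-regular, let $p$ be large and let $\tau=\sqrt{2/p}$. Let $M_p\subset Y\times\R^p$ be the preimage of $\Sigma_\tau$ under the map of Lemma \ref{maps}(1). It is minimal for $\D_Y+\frac12\LL$. On spherical harmonics of degree $\ell$, its Jacobi operator is
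\begin{equation}\label{sector}
L_\tau-\frac{\ell\,\bigl(1+\frac12\tau^2(\ell-2)\bigr)}{2(1+\tau x)},
\end{equation}
where $L_\tau$ belongs to $\Sigma_\tau$. This tends to $L-\ell/2$ as $p\to\infty$. Let $\mu_\ell$ be its eigenvalue near $1-\ell/2$.

Let $z$ denote one or two of the coordinates of $X\in\R^p$, and put $\tilde z=\sqrt p\,z/|X|$. Call a sequence of functions or differential operators \emph{tame} if it is polynomial in $\tilde z$ of bounded degree, with coefficients that converge smoothly in the variables of $Y\times\R_x$. Both $z$ and $\partial_z$ are tame, with limits $\tilde z$ and $\partial_{\tilde z}$.

On polynomials in $\tilde z$, the Laplacian of $S^{p-1}(\sqrt p)$ tends to $\LL$. Spherical harmonics therefore tend to Hermite polynomials, and spherical means tend to Gaussian means. Hence integrals of tame functions converge. A resolvent of the Jacobi operator preserves tameness, provided that its limit exists in the degrees $\ell$ that occur.

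\begin{lemma}\label{key}
As $p\to\infty$,
\begin{equation}\label{mu}
p(\mu_0-1)\to-\frac{4(v(1)-3a)}m,\qquad p\,\mu_2\to-\frac{4(v(1)+3a)}m .
\end{equation}
Let $0<\omega<2$ and $\omega/2\in\Omega_r$. If one coordinate line of $\R^p$ is deformed by $\D^\eta$ or by $\mathcal E_\omega^\eta$, then $p^2$ times the response of $M_p$ tends respectively to
\begin{equation}\label{rec}
\begin{aligned}
a^*&=24\,v(\tfrac32)+4\,v(\tfrac12)+14a,\\
v^*(\omega)&=8\,v(1+\tfrac\omega2)+4\,v(\tfrac\omega2)+(24-18\omega)a .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We use four probability spaces $Z'$, each with an eigenfunction $Q$ of eigenvalue $-2$:
\begin{itemize}
\item[(A)] $\R$ with $\D^\eta$, and $Q=z^2-2\eta z-1$;
\item[(B)] $\R\times S^1$ with $\mathcal E^\eta_\omega$, and $Q=(z^2-1)\varphi_2$;
\item[(C)] $\R\times S^1$ with $\mathcal E^0_2$, and $Q=z^2-1+\eta\xi$;
\item[(D)] $\R^2$ with $\LL$, and $Q=(1+\eta)z_1^2+(1-\eta)z_2^2-2$.
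\end{itemize}
Let $j=2$ in case (D) and $j=1$ otherwise. Write $\frac14\Gamma(Q)-Q-j=\eta g+O(\eta^2)$. The law of $Q$ is even in $\eta$; let $k_i$ be the coefficient of $\eta^2$ in its $i$-th cumulant. We find
$$
\begin{array}{c|c|c}
&g&(k_2,k_3,k_4)\\ \hline
\rm(A)&\He_3(z)+3z&(2,\ 40,\ 864)\\
\rm(B)&\bigl((2-\omega)\He_2(z)+4-\omega\bigr)\xi&(8-6\omega,\ 96-72\omega,\ 1344-864\omega)\\
\rm(C)&-\xi&(1,\ 0,\ 0)\\
\rm(D)&z_1^2-z_2^2&(4,\ 48,\ 576)
\end{array}
$$
In (A), the rule $\E z^{i+1}=i(\E z^{i-1}+\eta\E z^i)$ shows that $\E Q^i$ equals $2+2\eta^2$, $8+40\eta^2$, $60+888\eta^2$ for $i=2,3,4$. In (B), the corresponding moments of $z^2-1$ are $2-6\omega\eta^2$, $8-72\omega\eta^2$, $60-936\omega\eta^2$, and $\E\varphi_2^i=1+2i(i-1)\eta^2$.

Decompose $g=\sum_\kappa g_\kappa$, where $g_\kappa$ has eigenvalue $-2\kappa$ at $\eta=0$. In all four cases,
\begin{equation}\label{beta}
\beta:=\frac{k_4}{24}-\frac{k_3}2+k_2=\sum_\kappa\frac{\E g_\kappa^2}{2-\kappa}.
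\end{equation}
The common values are $18$, $16-6\omega$, $1$ and $4$.

Let $Z=\R^{p-j}_y\times Z'$, with half the product operator. Let $x$ be the multiple of $|y|^2-(p-j)+Q$ with variance $1$, and put $\tau=\frac12\E x^3$. In the notation of the previous proof,
$$G_1=\frac gp,\qquad\tau^2=\frac2p+\frac{\eta^2}{p^2}\Bigl(\frac{k_3}2-3k_2\Bigr).$$
Thus $\gamma_\tau$ is the normalized chi-square law with $p+c\eta^2$ degrees of freedom, where $c=\frac32k_2-\frac14k_3$.

Write $\log\E e^{iuQ}=j\psi(u)+\eta^2\psi_2(u)$, with $\psi=-iu-\frac12\log(1-2iu)$. Then
$$\Phi(\lambda)=\psi_2(u)-c\,\psi(u)+\Bigl(\frac c2-\frac{k_2}4\Bigr)u\psi'(u),\qquad u=\frac\lambda{\sqrt{2p}} .$$
As a function of $u$, the right side is independent of $p$ and equals $\beta u^4+O(u^5)$. It grows at most polynomially, and so does its derivative. Since $|\widehat\gamma_\tau|=(1+2\lambda^2/p)^{-p/4}$ at $\eta=0$, dominated convergence in \eqref{four} gives, locally uniformly,
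$$p^2\chi\to\tfrac14\beta\He_4,\qquad p^2\bar G\to\beta\He_2 .$$
Moreover $p^2\E[G_1^2\,|\,x]\to\E g^2$, and $pe$ is tame with limit $g\sigma$. By \eqref{pull}, \eqref{beta} and \eqref{inv},
\begin{equation}\label{lim}
p^2\Bigl(\bigl[\,|\widehat\Sigma|\,\bigr]_2+\tfrac12\langle e,L^{-1}e\rangle\Bigr)\longrightarrow
\Bigl(\frac{k_3}2-3k_2\Bigr)a+\sum_\kappa\frac{v(\kappa)\,\E g_\kappa^2}{(2-\kappa)^2}.
\end{equation}
In cases (A) and (B) all $\kappa$ lie in $\Omega_r$, and \eqref{lim} is \eqref{rec}.

In cases (C) and (D) we work on the multiples of $g$ by functions on $\Sigma_\tau$. There the Jacobi operator has one small eigenvalue $\mu$, namely $\mu_0-1$ or $\mu_2$. Formula \eqref{lim} holds if $L^{-1}$ is taken on the orthogonal complement of the corresponding eigenfunction.

In these two cases the ambient structure does not depend on $\eta$. So $e=-L\phi$ and $[\,|\widehat\Sigma|\,]_2=-\frac12\langle\phi,L\phi\rangle$, where $\phi=\pm g\,d_x/\sqrt{2p}$ is the normal speed. The bracket on the left of \eqref{lim} is therefore $-\frac12\mu\|\phi_0\|^2$, where $\phi_0$ is the component of $\phi$ along the eigenfunction. Since $2p\|\phi_0\|^2\to m\,\E g^2$, we obtain \eqref{mu}.
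\end{proof}

\section{Proof of the main result}

Put $a_0=1$ and $v_0(\omega)=6\omega-3\omega^2$, and obtain $(a_{k+1},v_{k+1})$ from $(a_k,v_k)$ by \eqref{rec}. If $v_k=\alpha_0+\alpha_1\omega+\alpha_2\omega^2$, then
\begin{align*}
v_{k+1}&=(12\alpha_0+8\alpha_1+8\alpha_2+24a_k)+(6\alpha_1+8\alpha_2-18a_k)\omega+3\alpha_2\omega^2,\\
a_{k+1}&=28\alpha_0+38\alpha_1+55\alpha_2+14a_k,
\end{align*}
and hence
$$v_{k+1}(1)-3a_{k+1}=-72\alpha_0-100\alpha_1-146\alpha_2-36a_k .$$
By induction, all these numbers are integers and $\alpha_2$ is odd. So $a_k$ is odd and $v_{k+1}(1)-3a_{k+1}\equiv2\pmod4$. In particular,
\begin{equation}\label{parity}
a_k\ne0,\qquad v_{k+1}(1)\ne3a_{k+1}\qquad(k\ge0).
\end{equation}

Call a pair \emph{Euclidean} if $Y$ is a reduction with factor $2$ of an open subset of $(\R^N,\LL)$, and the function $|Z|^2$, $Z\in\R^N$, descends to $Y$. The measure on $Y$ is taken to be a multiple of the image of the Gaussian measure. The Euler field, being the gradient of $\frac12|Z|^2$, then descends too. By Lemma \ref{red}, $M_p$ lifts to a closed embedded self-shrinker $\widehat M_p\subset\R^{N+p}$. For such a pair we put
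$$b=2+\frac{24a}m+\frac1m\int_\Sigma\bigl(|Z|^2-N+2x^2\bigr)\nu_x^2 .$$

\begin{theorem}\label{ind}
For all $k\ge0$, $r\ge1$ and $\varepsilon>0$, there is an $r$-regular Euclidean pair such that
\begin{enumerate}
\item $|V-2^k|<\varepsilon$ on $\Sigma$, and $\max_i|\lambda_i|<\varepsilon$ on $\widehat M_p$ for all large $p$;
\item for some $c>0$, $|ca-a_k|<\varepsilon$ and $|cv(\omega)-v_k(\omega)|<\varepsilon$ for all $\omega\in\Omega_r$;
\item $b\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k=0$, let $Y$ be a point, $N=0$ and $\Sigma=\{0\}$. Then $L=V=1$, and $\widehat M_p$ is the round sphere. We have $\Sigma_\tau=\{-\tau/2\}$, and Stirling's formula gives $\gamma_\tau(0)=\gamma_0(0)(1-\tau^2/12+O(\tau^4))$. Hence $a=m(\frac18-\frac1{12})=m/24$. By \eqref{inv}, $v(\omega)=m\,\omega(2-\omega)/8$. So (2) holds with $c=24/m$, and $b=3$.

Now take a pair $(Y,\Sigma)$ for $k$ that is $(r+1)$-regular, with a much smaller $\varepsilon$. By \eqref{parity} we may assume that $a\ne0$ and $v^*(1)\ne3a^*$. We first choose $p$ large, and then a parameter $t$ small.

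\vskip2mm
\noindent{\bf 1. The spectrum of $M_p$.}

The mean curvature of $\widehat M_p$ and the $\R^p$-components of its normal are eigenfunctions. Hence $\mu_0=1$ and $\mu_1=\frac12$ exactly. By \eqref{mu}, $v(1)=3a$ and
\begin{equation}\label{mu2}
p\,\mu_2\to-24a/m\ne0 .
\end{equation}
The operators \eqref{sector} are negative for large $\ell$, uniformly in $p$. So for large $p$ they have no eigenvalues in $D_{r+1}$ other than $\mu_0$ and $\mu_1$.

From now on we double the operator on $Y\times\R^p$, so that it is induced by $\LL$ on $\R^{N+p}$. The eigenvalues of $M_p$ in $D_r$ are then $2$, with eigenfunction $H$, and $1$, with the $\R^p$-components of $\nu$ as eigenfunctions. In particular the Jacobi operator is invertible, with no symmetry imposed in $\R^p$.

Single out a coordinate $z$ of $\R^p$ and add $O(p-1)$ to the symmetry group. Then $M_p$ is an $r$-regular pair. By Lemmas \ref{ident} and \ref{key}, its invariants satisfy
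\begin{equation}\label{new}
p^2a(M_p)\to\sqrt2\,a^*,\qquad p^2v(M_p)(\omega)\to\sqrt2\,v^*(\omega)
\end{equation}
for $\omega\in\Omega_r\cup\{1\}$. The factor $\sqrt2$ comes from doubling the operator. Since $\sqrt p\,\nu_z$ is tame with limit $\tilde z\nu_x$, we also have
\begin{equation}\label{small}
\frac{a(M_p)}{m(M_p)}\to0,\qquad\frac{\int z^2\nu_z^2}{\int\nu_z^2}\to3 .
\end{equation}

\vskip2mm
\noindent{\bf 2. The new pair.}

Let $s$ be a second coordinate of $\R^p$, and let $w\in\R^{N+p-2}$ denote all coordinates other than $z$ and $s$. We now add only $O(p-2)$ to the symmetry group. The operator
\begin{equation}\label{def}
\D^0_z+\D^t_s+\rho^{-1}\bigl(\LL_w-t^2(E_w^2-E_w)\bigr),\qquad\rho=1+ts,
\end{equation}
descends to $Y\times\R^p$. Let $\Sigma'_t$ be the corresponding minimal deformation of $M_p$, and let $Y'_t$ be a suitable relatively compact open subset of $Y\times\R^{p-2}\times\R_s$.

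Let $t=\sqrt{2/K}$, where $K$ is a large multiple of $2^{N+p-2}$. By Lemma \ref{maps}(2), $(Y_t',\Sigma_t')$ is a Euclidean pair, with $z$ in the role of $x$. To show that it is $r$-regular, we must show that the double eigenvalue $1$ splits and that the eigenvalue $2$ moves.

\vskip2mm
\noindent{\bf 3. The eigenvalue $1$ splits.}

Replace $\D_z^0$ in \eqref{def} by $\D_z^{t'}$. Project $\nu_z$ and $\nu_s$ to the spectral subspace near $1$, and let $B(t',t)$ be the matrix of $L-1$ in this basis.

The reflections in $z$ and in $s$ change the signs of $t'$ and of $t$ respectively. So the diagonal entries of $B$ are even in each parameter, and the other entries are odd in each. The normal component along an undeformed line remains an eigenfunction with eigenvalue $1$. Since $L$ is self-adjoint and $\|\nu_z\|=\|\nu_s\|$, it follows that
$$B=\begin{pmatrix}b_1t'^2&b_0tt'\\b_0tt'&b_2t^2\end{pmatrix}+O(t^4+t'^4).$$
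Apply \eqref{mu} to the pair $M_p$. By \eqref{new} and $v^*(1)\ne3a^*$, we get $b_1\ne0$.

For $t'=t=\sqrt{2/K}$, the hypersurface lifts to a self-shrinker in $\R^K\times\R^K$. Its mean curvature is a multiple of $\partial_\nu(z+s)$. This gives a null vector of $B$ that tends to $(1,1)$ as $K\to\infty$. Therefore $b_2=-b_0=b_1\ne0$, and the eigenvalue $1$ of $\Sigma'_t$ is simple for small $t\ne0$.

\vskip2mm
\noindent{\bf 4. The eigenvalue $2$ moves.}

This eigenvalue is simple and even in $t$. So it equals $2+(b'+b'')t^2+O(t^4)$, where $b'$ is the first order effect of the perturbation $-(E_w^2-E_w)$, and $b''$ is the coefficient obtained when that term is omitted from \eqref{def}. We claim that
\begin{equation}\label{claim}
b'+b''\to b\qquad(p\to\infty).
\end{equation}
Since $b\ne0$, this suffices. We write $\langle f\rangle=\int fH^2/\int H^2$ on $M_p$, and $q=N+p$.

\vskip1mm
\noindent\emph{The term $b'$.} Consider first the operator $\mathcal S_\delta$ in all the variables $X\in\R^q$. If $1/\delta$ is an integer, it is $\delta$ times the Laplacian of the unit sphere in $\R^q\times\R^{l+1}$, $l=1/\delta-q$, on $O(l+1)$-invariant functions. The radius in $\R^{l+1}$ is $R=(1-\delta|X|^2)^{1/2}$.

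The $\R^{l+1}$-components of the normal are the products of $u=\partial_\nu R$ with first spherical harmonics. So the identity $L\nu_i=n\nu_i$ in the sphere becomes
$$Lu=\Bigl(1-\delta+\frac{1-q\delta}{R^2}\Bigr)u=\bigl(2+\delta(|X|^2-q-1)+O(\delta^2)\bigr)u .$$
After normalization, $u\to H$ as $\delta\to0$. Pairing with the true eigenfunction, we see that the first order effect of $-(E^2-E)$ is $\langle|X|^2-q\rangle-1$.

Our perturbation differs from this one by $2EE_2-E_2^2-E_2$, where $E_2=z\partial_z+s\partial_s$. The first order effect is linear and $O(p)$-invariant, so we may average this difference over $O(p)$. On functions on $Y\times\R_x$, the Euler field of $\R^p$ is $2(x+1/\tau)\partial_x$, and $E_2$ is $\tau(z^2+s^2)\partial_x$. So the average tends to $8\partial_x^2$. At $\tau=0$ this perturbation only rescales $x$, and has no effect on the spectrum. Hence
$$b'=\langle|Z|^2-N\rangle+\frac2\tau\langle x\rangle-1+o(1).$$

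To find $\langle x\rangle$, let $\ell$ be real in \eqref{sector}. The eigenvalue $\mu_\ell$ is even in $\tau$, and by second order perturbation theory its $\tau^2$-coefficient is a quadratic polynomial in $\ell$. Its values at $\ell=0,1,2$ are known from Step 1 and \eqref{mu2}, so
$$\mu_\ell=1-\frac\ell2-\frac{6a}m\,\ell(\ell-1)\tau^2+O(\tau^4).$$
Differentiating \eqref{sector} in $\ell$ at $\ell=0$ gives
$$(1-\tau^2)\bigl\langle(1+\tau x)^{-1}\bigr\rangle=1-\frac{12a}m\tau^2+O(\tau^4).$$
Thus $\langle x\rangle/\tau=\langle x^2\rangle-1+12a/m+o(1)$. After normalization $H$ tends to $\nu_x$, and we conclude that $b'\to b-5$.

\vskip1mm
\noindent\emph{The term $b''$.} The Taylor coefficients in $t$ of $\D^0_z+\D^t_s+\rho^{-1}\LL_w$ are tame. Write the deformed hypersurface as a normal graph $tu_1+t^2u_2+\cdots$ over $M_p$.

The function $u_1$ and the first correction of the eigenfunction involve only odd degrees $\ell$. The limiting operators to be inverted are $2L_\Sigma-\ell$ and $2L_\Sigma-\ell-2$. They are invertible, so both functions are tame. The function $u_2$ enters $b''$ through an $O(p)$-invariant linear functional. So only its spherical mean matters, and that mean is tame because $L_\Sigma$ is invertible. Hence $b''$ converges to the corresponding coefficient for the limiting operator
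$$\D^0_z+\D^t_s+2\rho^{-1}(\D_Y+\D_x^0).$$

For this operator, $\Sigma\times\R^2$ is minimal for every $t$, and its area element carries the factor $\rho^{-1/2}\gamma_t(s)$. By \eqref{HA}, its Jacobi operator sends $\rho^{1/2}u$ to
$$\rho^{1/2}\Bigl(\D^0_z+\D^t_s+\frac t2\partial_s+2\rho^{-1}L_\Sigma\Bigr)u .$$
The choice $u=\rho^{-\mu}\nu_x$ gives an eigenfunction with eigenvalue $\mu$ if $\mu-t^2\mu(\mu+\frac12)=2$. So $\mu=2+5t^2+O(t^4)$ and $b''\to5$. This proves \eqref{claim}.

\vskip2mm
\noindent{\bf 5. Verification of {\rm(1)--(3)}.}

By Steps 3 and 4, $(Y'_t,\Sigma'_t)$ is $r$-regular for small $t$. As $t\to0$, its invariants $a$ and $v(\omega)$, $\omega\in\Omega_r$, converge to those of $M_p$. So (2) follows from \eqref{new}.

For (3), consider the eigenfunction $\nu_z$ of $\Sigma'_t$. Its first correction in $t$ is odd in both $z$ and $s$. It therefore involves only even degrees $\ell$, for which $2L_\Sigma-\ell-1$ is invertible, and we may pass to the limit $p\to\infty$ as in Step 4. The limiting eigenfunction is $z\rho^{1/2-\mu}\nu_x$, and $\int s\rho^{-7/2}\gamma_t\,ds=-\frac72t+O(t^2)$. On $\R^K$ we have $|Z|^2-K=2s/t$. Hence
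$$\lim_{p\to\infty}\ \lim_{t\to0}\ \frac{\int(|Z|^2-K)\nu_z^2}{\int\nu_z^2}=-7 .$$
By \eqref{small}, the invariant $b$ of the new pair is close to $2+0-7+6=1$. This proves (3).

The potential $V$ of $\Sigma'_t$ is close to that of $M_p$, which is close to $2^{k+1}$ by Lemma \ref{red}. Finally, consider the self-shrinker in $\R^K\times\R^{p'}$ obtained by rotating the new pair. It is the preimage of a $C^2$-small perturbation of $\widehat M_p$ under the map $\Pi$ given by \eqref{cliff} and Lemma \ref{maps}(1). Along it, $d\Pi\,d\Pi^{\mathsf T}\to2I$ as $K,p'\to\infty$, and the Hessians of the components of $\Pi$ tend to $0$ in operator norm. So its principal curvatures are bounded by $\sqrt2\max_{\widehat M_p}|\lambda_i|+o(1)$. This proves (1).
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} Take a pair from Theorem \ref{ind} with $k-1$, $r=1$ and $\varepsilon/3$. For every large $p$, $\widehat M_p$ is a closed embedded self-shrinker in $\R^{N+p}$ with $\max_i|\lambda_i|<\varepsilon$. By Lemma \ref{red}, $S+1$ is twice the potential $V$ of $\Sigma_\tau$. Hence $|S+1-2^k|<\varepsilon$ for large $p$. Any component of $\widehat M_p$ has the required properties. \hfill$\square$

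\vskip3mm
\noindent{\it Proof of Theorem \ref{sphere}.} In the same way, choose $\widehat M_p\subset\R^q$ with $|S+1-2^{k-1}|<\varepsilon/3$. The Jacobi operator of $M_p$ is invertible on $O(p)$-invariant functions, and $\mathcal S_\delta$ descends to $Y\times\R^p$. So for small $\delta$, $\widehat M_p$ deforms to a hypersurface that is minimal for $\mathcal S_\delta$, with $|V-2^{k-1}|<\varepsilon/3$.

Let $\delta=2/K$, where $K$ is a large multiple of $2^q$. By Lemmas \ref{red} and \ref{maps}, the preimage of this hypersurface is a closed embedded minimal hypersurface of $S^{K-1}$. Its dimension is $n=K-2$, and $S+n=2(n+2)V$. Hence $|S/n-(2^k-1)|<\varepsilon$ for large $K$. \hfill$\square$

\end{document}
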